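\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\RR{{\bf R}}
\def\QQ{{\bf Q}}
\def\EE{{\bf E}}
\def\mGamma{{\mit\Gamma}}
\def\mLambda{{\mit\Lambda}}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\title{The Limits of Polynomial Solvability\\ in Generalized Minimum 0-Extension Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hirai proved that the minimum $0$-extension problem on an orientable modular graph is solvable in polynomial time, complementing a hardness theorem of Karzanov. This classification was later extended by Dvorak and Kolmogorov to one family of additional unary costs, and in part by Hirai and Mizutani to directed metrics.

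We give the classification for every directed metric together with every finite set of additional cost functions, of any arity. The problem is polynomially solvable if the metric is modular and its graph has an orientation satisfying explicit parity conditions, and is NP-hard otherwise.

We also study costs given by an evaluation oracle. Hirai asked whether submodular functions on products of modular semilattices can be minimized in polynomial time in this model. The answer is negative: $k$-submodular functions need exponentially many queries for every $k\geq 3$. On the other hand, we give a polynomial time algorithm for products of arbitrary finite lattices.
\end{abstract}

\section{Introduction}

A {\em directed metric} on a finite set $D$ is a function $\mu:D\times D\to\QQ_+$ with $\mu(x,x)=0$, $\mu(x,y)+\mu(y,z)\geq\mu(x,z)$, and $\mu(x,y)+\mu(y,x)>0$ for $x\neq y$. A {\em cost function} is a function $D^k\to\QQ$ for some $k$. Fix a directed metric $\mu$ and a finite set $\Phi$ of cost functions. We study the following problem.
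\begin{description}
\item[{{\bf 0-Ext}$[\mu;\Phi]$:}] Given a nonnegative rational combination of terms
\[
\mu(x_i,x_j),\quad \mu(s,x_i),\quad \mu(x_i,s),\quad f(x_{i_1},\ldots,x_{i_k})\qquad (s\in D,\ f\in\Phi),
\]
minimize it over $(x_1,\ldots,x_n)\in D^n$.
\end{description}
We write {\bf 0-Ext}$[\mu]$ when $\Phi=\emptyset$. For symmetric $\mu$ this is Karzanov's {\em minimum $0$-extension problem}~\cite{Kar98}, in its multifacility location form. Our question is:
\begin{quote}
{\em For which pairs $(\mu,\Phi)$ does {\bf 0-Ext}$[\mu;\Phi]$ have a polynomial time algorithm?}
\end{quote}

We need some terminology to state the known answers. Put
\[
d(x,y):=\frac{\mu(x,y)+\mu(y,x)}{2},\qquad I(x,y):=\{z\mid d(x,z)+d(z,y)=d(x,y)\}.
\]
Call $\mu$ {\em modular} if $I(x,y)\cap I(y,z)\cap I(z,x)\neq\emptyset$ for all $x,y,z$. The {\em support graph} $\mGamma$ has vertex set $D$, and distinct $x,y$ are adjacent if $I(x,y)=\{x,y\}$. An {\em orientation} $o$ of $\mGamma$ selects a lower end for each edge. It is {\em admissible} if, in every 4-cycle $(x,y,y',x')$, $x$ is the lower end of $xy$ exactly when $x'$ is the lower end of $x'y'$. We write $x\preceq y$ if there is an ascending path from $x$ to $y$, and call $x,y$ {\em comparable} if $x\preceq y$ or $y\preceq x$.

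\begin{Thm}[Hirai~\cite{H16}; Karzanov~\cite{Kar98,Kar04} for hardness]\label{thm:H}
Let $\mu$ be symmetric. If $\mu$ is modular and $\mGamma$ has an admissible orientation, then {\bf 0-Ext}$[\mu]$ is polynomially solvable. Otherwise it is NP-hard.
\end{Thm}

The algorithm was improved in \cite{H18,DK}. Dvorak and Kolmogorov also proved that the basic LP relaxation is exact, and allowed distances to two-element sets as costs.

\begin{Thm}[\cite{DK}]\label{thm:DK}
Let $\mu$ be symmetric, let $F$ be a set of pairs in $D$, and let $\Phi$ consist of the functions $\min\{\mu(s,\cdot),\mu(t,\cdot)\}$ for $\{s,t\}\in F$. If $\mu$ is modular and some admissible orientation makes all pairs in $F$ comparable, then {\bf 0-Ext}$[\mu;\Phi]$ is polynomially solvable. Otherwise it is NP-hard.
\end{Thm}

Directed metrics were studied by Hirai and Mizutani. Call $\mu$ {\em orbit-invariant} if $\mu(x,y)=\mu(x',y')$ for every 4-cycle $(x,y,y',x')$ of $\mGamma$. A pair of distinct points $x,y$ is {\em biased} if
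\begin{equation}\label{eqn:biased}
\mu(x,z)\mu(y,z)-\mu(z,x)\mu(z,y)
\end{equation}
is positive for all $z\in I(x,y)\setminus\{x,y\}$, or is negative for all such $z$. A {\em biased non-collinear triple} consists of three pairwise biased points, none lying in the interval of the other two.

\begin{Thm}[\cite{HM}]\label{thm:HM}
{\bf 0-Ext}$[\mu]$ is NP-hard if $\mu$ is not modular, $\mu$ is not orbit-invariant, $\mGamma$ has no admissible orientation, or there is a biased non-collinear triple. If none of these occurs and $\mGamma$ is a star or the covering graph of a modular lattice, then it is polynomially solvable.
\end{Thm}

Theorem~\ref{thm:HM} leaves the other graphs open, trees included. By Thapper and \v{Z}ivn\'y~\cite{TZ}, each problem {\bf 0-Ext}$[\mu;\Phi]$ is polynomially solvable or NP-hard. Their criterion is the feasibility of a linear system indexed by all binary operations on $D$, and it does not describe the tractable metrics and costs. Our main result is such a description.

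A pair of distinct points $x,y$ is {\em concave} for $u:D\to\QQ$ if
\begin{equation}\label{eqn:concave}
u(z)>\frac{d(z,y)u(x)+d(x,z)u(y)}{d(x,y)}\qquad (z\in I(x,y)\setminus\{x,y\}).
\end{equation}
A {\em section} of $f:D^k\to\QQ$ is a unary function obtained by fixing all variables but one. An admissible orientation $o$ induces one on the Cartesian power $\mGamma^k$. Each 4-cycle of $\mGamma^k$ then has a {\em bottom} and a {\em top}, which are opposite vertices. We call $f$ {\em $o$-convex} if
\begin{itemize}
\item[(C1)] $f(p)+f(q)\geq f(r)+f(t)$ for every 4-cycle $(p,r,q,t)$ of $\mGamma^k$ with bottom $r$ and top $t$, and
\item[(C2)] every pair that is concave for a section of $f$ is comparable.
\end{itemize}

\begin{Thm}\label{thm:main}
Suppose that $\mu$ is modular and orbit-invariant, and that $\mGamma$ has an admissible orientation $o$ for which every biased pair is comparable and every $f\in\Phi$ is $o$-convex. Then {\bf 0-Ext}$[\mu;\Phi]$ is polynomially solvable. In all other cases it is NP-hard. The condition can be tested in time polynomial in the size of the tables of $\mu$ and $\Phi$.
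\end{Thm}

For symmetric $\mu$ the only biased pairs are the edges, so Theorem~\ref{thm:H} is a special case. Theorem~\ref{thm:main} covers distances to sets of any size, in place of the pairs in Theorem~\ref{thm:DK}. With $\Phi=\emptyset$ it completes the classification of directed metrics. Both parts of Theorem~\ref{thm:HM} are strictly extended; see Section~\ref{subsec:examples}.

Next suppose that the additional cost depends on all $n$ variables and is given by an evaluation oracle. The algorithm of \cite{H16} then has to minimize a submodular function on a product of modular semilattices in the oracle model, and the complexity of this task is left open there. Two special cases have been studied in their own right.

The first is a product of lattices. Polynomial time algorithms are known for distributive lattices~\cite{GLS}, for a class of lattices containing the pentagon~\cite{KL}, and for diamonds~\cite{FKMTT} (following~\cite{Kui}). The general case is stated as open in \cite[Section 1.5]{KTZ}. We solve it, without assuming modularity.

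\begin{Thm}\label{thm:lattice}
Let ${\cal L}_1,\ldots,{\cal L}_n$ be explicitly given finite lattices. A submodular function $f:{\cal L}_1\times\cdots\times{\cal L}_n\to\QQ$ given by an evaluation oracle can be minimized in time polynomial in $N:=\sum_i|{\cal L}_i|$ and the bit size of its values. The number of queries is bounded by a polynomial in $N$ alone.
\end{Thm}

The second is a product of stars $K_{1,k}$, where one obtains the $k$-submodular functions. These can be minimized in polynomial time for $k\leq2$~\cite{GLS,FI}. The case $k\geq3$ was raised by Huber and Kolmogorov~\cite{HK}.

\begin{Thm}\label{thm:lower}
Let $k\geq3$. A randomized algorithm that finds a minimizer of every $k$-submodular function of $n$ variables with probability at least $1/2$ makes at least $\frac12\bigl(\frac{k}{2\sqrt{k-1}}\bigr)^n-1$ queries in the worst case.
\end{Thm}

\paragraph{Overview.}
The hardness part of Theorem~\ref{thm:main} uses the theorem of \cite{TZ}. We show that each operation in a symmetric idempotent fractional polymorphism of $d$ defines an admissible orientation $o$, and that all functions with this fractional polymorphism are $o$-convex. Orienting pairs by a binary operation is familiar from conservative valued CSP~\cite{KZ}.

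For tractability we show that an $o$-convex function is submodular, in Hirai's sense, on every principal filter and every principal ideal. Functions with the latter property belong to the framework of L-convex functions on extended modular complexes~\cite{DK}, and the credit for their tractability goes to that paper. We include a short proof based on the descent and scaling arguments of \cite{H16}. What is new is that, for modular $\mu$, this class captures every case of {\bf 0-Ext}$[\mu;\Phi]$ that is not NP-hard, and that the conditions above recognize these cases.

Theorem~\ref{thm:lattice} replaces Edmonds' greedy algorithm~\cite{Edm} by a weaker procedure, which still suffices for the ellipsoid method~\cite{GLS}. Given a probability distribution on each ${\cal L}_i$, it finds a point $x$ and a separable minorant of $f$ with expectation at least $f(x)$. It uses a chain associated with each distribution. This chain is analogous to a Harder--Narasimhan filtration, and was suggested by the critical subspace induction for Brascamp--Lieb inequalities~\cite{BCCT}. Theorem~\ref{thm:lower} uses the standard method of hiding a random optimum; see, e.g., \cite{SF}.

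\paragraph{Organization.}
Section~\ref{sec:pre} lists the results that we quote. Section~\ref{sec:convex} studies $o$-convex functions. Section~\ref{sec:oracle} proves Theorems~\ref{thm:lattice} and~\ref{thm:lower}. Section~\ref{sec:ext} proves Theorem~\ref{thm:main} and gives examples.

\paragraph{Notation.}
Expectation is denoted by $\EE$. In a poset, $[a,b]:=\{x\mid a\preceq x\preceq b\}$, $(a)^\uparrow:=\{x\mid x\succeq a\}$, and $(a)^\downarrow:=\{x\mid x\preceq a\}$. The least and greatest elements of a lattice are ${\bf 0}$ and ${\bf 1}$. A function $g$ on a lattice is {\em submodular} if $g(a)+g(b)\geq g(a\wedge b)+g(a\vee b)$ for all $a,b$. Statement numbers in \cite{H16} refer to the arXiv version.

\section{Preliminaries}\label{sec:pre}

\subsection{Valued CSP}
For a finite set $\mLambda$ of cost functions, {\bf VCSP}$[\mLambda]$ is the problem of minimizing a nonnegative combination of members of $\mLambda$ applied to tuples of variables. Thus {\bf 0-Ext}$[\mu;\Phi]$ is {\bf VCSP}$[\mLambda_\mu\cup\Phi]$, where $\mLambda_\mu:=\{\mu\}\cup\{\mu(s,\cdot),\mu(\cdot,s)\mid s\in D\}$.

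Let $\omega$ be a probability distribution on operations $\vartheta:D^2\to D$ that are symmetric ($\vartheta(x,y)=\vartheta(y,x)$) and idempotent ($\vartheta(x,x)=x$). Operations act on tuples componentwise. We say that $\omega$ {\em improves} $f:D^k\to\QQ$ if
\begin{equation}\label{eqn:improve}
\EE_{\vartheta\sim\omega}\, f(\vartheta(x,y))\leq\frac{f(x)+f(y)}{2}\qquad(x,y\in D^k).
\end{equation}
By idempotence, $\omega$ then improves every section of $f$.

\begin{Thm}[\cite{TZ}; see {\cite[Theorem 6.1]{H16}}]\label{thm:TZ}
If no such $\omega$ improves all members of $\mLambda_\mu\cup\Phi$, then {\bf VCSP}$[\mLambda_\mu\cup\Phi]$ is NP-hard.
\end{Thm}
The theorem is stated in \cite{TZ} for core languages. Our language is a core: each $s\in D$ is the unique minimizer of $\mu(s,\cdot)+\mu(\cdot,s)$, so a unary fractional polymorphism is supported on the identity.

\subsection{Modular metrics}
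Let $d$ be modular and let $o$ be any admissible orientation of $\mGamma$. We use the following facts; the first does not require $o$ to exist.
\begin{itemize}
\item[(M1)] $\mGamma$ is a modular graph, and in particular bipartite. The metric $d$ is its path metric for the edge lengths $d(x,y)$. Opposite edges of a 4-cycle have equal length, and the shortest paths are the same as for unit lengths \cite[Section 5.4, Lemma 2.7]{H16}.
\item[(M2)] $\preceq$ is a partial order. For $x\preceq y$, the shortest paths from $x$ to $y$ are exactly the ascending ones \cite[Lemmas 2.4, 4.13]{H16}.
\item[(M3)] Each $(s)^\uparrow$ contains the interval $I(p,q)$ of any two of its points. It is a modular semilattice with valuation $d(s,\cdot)$ \cite[Lemmas 2.14, 4.14]{H16}.
\item[(M4)] Let $p,q\in(s)^\uparrow$, $r=p\wedge q$, and $w\in I(p,q)$. Then $a:=w\wedge p\in[r,p]$, $b:=w\wedge q\in[r,q]$, $w=a\vee b$, and
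\[
d(r,w)=d(r,a)+d(r,b),\qquad d(p,w)=d(r,p)-d(r,a)+d(r,b).
\]
This is \cite[Lemma 2.15]{H16} combined with the valuation identity.
\end{itemize}
The reverse of $o$ is admissible too. Hence all statements about $(s)^\uparrow$ apply to $(s)^\downarrow$ with the order reversed.

\subsection{Submodular functions on modular semilattices}
Let $p,q\in(s)^\uparrow$ be incomparable, and let $r=p\wedge q$. The pair is {\em antipodal} if
\begin{equation}\label{eqn:antipodal}
\frac{d(r,a)}{d(r,p)}+\frac{d(r,b)}{d(r,q)}\leq1
\quad\mbox{whenever $a\in[r,p]$, $b\in[r,q]$, and $a\vee b$ exists.}
\end{equation}
For $x\in D^k$, let ${\cal L}=(x)^\uparrow=(x_1)^\uparrow\times\cdots\times(x_k)^\uparrow$. A function $f:{\cal L}\to\QQ$ is {\em submodular} in the sense of \cite{H16} if and only if
\begin{itemize}
\item[(S1)] $f(p)+f(q)\geq f(p\wedge q)+f(p\vee q)$ whenever $p\vee q$ exists and covers $p$ and $q$, and
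\item[(S2)] every section $u$ of $f$ and every antipodal pair $p,q$ in the corresponding factor satisfy, with $r=p\wedge q$,
\[
\frac{u(p)-u(r)}{d(r,p)}+\frac{u(q)-u(r)}{d(r,q)}\geq0.
\]
\end{itemize}
This follows from \cite[Proposition 3.8]{H16} by induction on $k$, and may be taken as the definition here. The proof of that proposition also shows that (S1) alone implies the same inequality for all $p,q$ having a join.

\begin{Thm}[{\cite[Lemma 4.18, Lemma 4.20, Theorem 3.9]{H16}}]\label{thm:facts}
\mbox{}
\begin{itemize}
\item[{\rm (1)}] $d$ is submodular on $(s)^\uparrow\times(t)^\uparrow$ for all $s,t\in D$.
\item[{\rm (2)}] If $f$ is submodular on ${\cal L}$, $f(p)\leq\alpha$, and $f(q)<\alpha$, then ${\cal L}$ contains a sequence $p=p_0,p_1,\ldots,p_m=q$ with consecutive terms comparable and $f(p_i)<\alpha$ for $i\geq1$.
\item[{\rm (3)}] A sum of submodular functions, each defined on a product of some factors of ${\cal L}$ and given by its table, can be minimized over ${\cal L}$ in polynomial time.
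\end{itemize}
\end{Thm}

\section{$o$-convex function on oriented modular graph}\label{sec:convex}
Throughout this section $d$ is modular. We state three results and then prove them in Section~\ref{subsec:convex_proofs}.

\subsection{Main properties}
\begin{Thm}\label{thm:necessary}
Suppose that $\omega$ improves $d$. Then $\mGamma$ has an admissible orientation $o$ such that every cost function improved by $\omega$ is $o$-convex.
\end{Thm}

Given an admissible orientation $o$, call $f:D^k\to\QQ$ {\em locally submodular} if it is submodular on $(x)^\uparrow$ and on $(x)^\downarrow$ for every $x\in D^k$. By (S1) and (S2), this property is preserved by nonnegative combinations, by adding dummy variables, and by fixing variables. By Theorem~\ref{thm:facts}~(1), $d$ and all $d(s,\cdot)$ have it.

\begin{Thm}\label{thm:sufficient}
Every $o$-convex function is locally submodular.
\end{Thm}

\begin{Prop}[cf.\ \cite{DK}]\label{prop:algorithm}
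If $\mLambda$ is a finite set of functions that are locally submodular for a common $o$, then {\bf VCSP}$[\mLambda]$ is polynomially solvable.
\end{Prop}

\subsection{Proofs}\label{subsec:convex_proofs}

\subsubsection{Proof of Theorem~\ref{thm:necessary}}
Below, $\vartheta$ ranges over the support of $\omega$. The hypothesis reads
\begin{equation}\label{eqn:contract}
\EE\, d(\vartheta(x,y),\vartheta(x',y'))\leq\frac{d(x,x')+d(y,y')}{2}.
\end{equation}
Taking $x'=y'=x$ and $x'=y'=y$ shows that $\EE\,d(x,\vartheta(x,y))$ and $\EE\,d(y,\vartheta(x,y))$ are at most $d(x,y)/2$. The triangle inequality then forces
\begin{equation}\label{eqn:midpoint}
\vartheta(x,y)\in I(x,y)\ \mbox{ for all }\vartheta,\qquad \EE\,d(x,\vartheta(x,y))=d(x,y)/2.
\end{equation}

\begin{Lem}\label{lem:between}
Suppose that $d(x,z)+d(z,z')+d(z',y)=d(x,y)$ and $\EE\,d(z,\vartheta(x,y))=d(x,y)/2$. Then $\vartheta(z,z')\in I(z,\vartheta(x,y))$ for all $\vartheta$.
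\end{Lem}
\begin{proof}
By (\ref{eqn:midpoint}) and (\ref{eqn:contract}),
\[
\EE\bigl[d(z,\vartheta(z,z'))+d(\vartheta(z,z'),\vartheta(x,y))\bigr]
\leq\frac{d(z,z')+d(z,x)+d(z',y)}{2}=\EE\,d(z,\vartheta(x,y)).
\]
So the triangle inequality is tight for every $\vartheta$.
\end{proof}
By (\ref{eqn:midpoint}), the second hypothesis always holds when $z=x$.

\paragraph{The orientation.}
If $xy$ is an edge, then by (\ref{eqn:midpoint}) $\vartheta(x,y)$ is $x$ or $y$, each with probability $1/2$. Let $o_\vartheta$ be the orientation in which $\vartheta(x,y)$ is the lower end of each edge $xy$.

Take a 4-cycle $(x,y,y',x')$. By (M1), $h:=d(x,x')=d(y,y')$, while $d(x,y')$ and $d(y,x')$ exceed $h$. Thus $d(\vartheta(x,y),\vartheta(x',y'))\geq h$, and (\ref{eqn:contract}) gives equality for every $\vartheta$. This says that every $o_\vartheta$ is admissible.

Fix any $\vartheta_0$ in the support and put $o:=o_{\vartheta_0}$. Let $f:D^k\to\QQ$ be improved by $\omega$.

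\paragraph{Condition (C1).}
Let $C=(p,r,q,t)$ be a 4-cycle of $\mGamma^k$ with bottom $r$ and top $t$ under $o$. We claim that, for every $\vartheta$, $w:=\vartheta(p,q)$ is the bottom of $C$ under $o_\vartheta$. If $C$ is the product of two edges in different coordinates, this holds by the definition of $o_\vartheta$. Otherwise only one coordinate varies on $C$, and we may assume $k=1$.

The vertices $p,q$ have no third common neighbor $z$. Indeed, under $o$ the cycle $(p,r,q,z)$ would give $p\prec z$, and $(p,t,q,z)$ would give $z\prec p$. Hence $w\in I(p,q)=\{p,q,r,t\}$. Lemma~\ref{lem:between} gives
\[
\vartheta(p,z')\in I(p,w),\qquad \vartheta(q,z')\in I(q,w)\qquad(z'\in\{r,t\}).
\]
If $w=p$, then $\vartheta(p,r)=\vartheta(p,t)=p$, so $p$ is the bottom. If $w=r$, then $\vartheta(p,t)=p$ and $\vartheta(q,t)=q$, so $t$ is the top and $r$ is the bottom. The cases $w=q$ and $w=t$ are symmetric. This proves the claim.

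Let $\beta_z$ be the probability that $z$ is the bottom of $C$. Each edge receives each direction with probability $1/2$. Therefore $\beta_r+\beta_p=\beta_r+\beta_q=\beta_t+\beta_p=1/2$. Also $\beta:=\beta_r\geq\omega(\vartheta_0)>0$. Now (\ref{eqn:improve}) becomes
\[
\beta\,(f(r)+f(t))+(1/2-\beta)(f(p)+f(q))\leq(f(p)+f(q))/2,
\]
which is (C1).

\paragraph{Condition (C2).}
Let $x,y$ be concave for a section $u$ of $f$. Write $\ell(z)$ for the right-hand side of (\ref{eqn:concave}). By (\ref{eqn:midpoint}) and (\ref{eqn:improve}),
\[
\EE\,\ell(\vartheta(x,y))=\frac{u(x)+u(y)}2\geq\EE\,u(\vartheta(x,y)).
\]
The function $u-\ell$ vanishes at $x,y$ and is positive elsewhere on $I(x,y)$. So $\vartheta(x,y)\in\{x,y\}$ for all $\vartheta$, and each value has probability $1/2$ by (\ref{eqn:midpoint}). In particular $\EE\,d(z,\vartheta(x,y))=d(x,y)/2$ for all $z\in I(x,y)$.

Assume $\vartheta_0(x,y)=x$, by symmetry. Let $z,z'$ be consecutive vertices, in this order, of a shortest path from $x$ to $y$. Lemma~\ref{lem:between} gives $\vartheta_0(z,z')\in I(z,x)$. Since $z'\notin I(z,x)$, we get $\vartheta_0(z,z')=z$. The path is therefore ascending, and $x\preceq y$. $\Box$

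\subsubsection{Proof of Theorem~\ref{thm:sufficient}}
Reversing $o$ does not affect $o$-convexity, so it suffices to treat $(x)^\uparrow$. Condition (S1) follows from (C1). To prove (S2), take a section $u$ and an antipodal pair $p,q$ in a factor $(s)^\uparrow$. Put $r:=p\wedge q$, $P:=d(r,p)$, and $Q:=d(r,q)$.

Consider sequences $p=w_0,w_1,\ldots,w_m=q$ of distinct points whose step lengths $l_i:=d(w_{i-1},w_i)$ sum to $d(p,q)$. Choose one that minimizes
\begin{equation}\label{eqn:area}
\sum_{i=1}^m l_i\,(u(w_{i-1})+u(w_i)),
\end{equation}
and, subject to this, has $m$ maximum. The sum is twice the area under the piecewise linear graph of $u$ along the sequence. Let $\sigma_i:=(u(w_i)-u(w_{i-1}))/l_i$. If $\sigma_i>\sigma_{i+1}$, deleting $w_i$ would decrease (\ref{eqn:area}). Hence
\begin{equation}\label{eqn:slopes}
\sigma_1\leq\sigma_2\leq\cdots\leq\sigma_m.
\end{equation}
Each pair $w_{i-1},w_i$ is concave for $u$, since otherwise a point violating (\ref{eqn:concave}) could be inserted without increasing (\ref{eqn:area}). By (C2), $w_{i-1}$ and $w_i$ are comparable.

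All $w_i$ lie in $I(p,q)\subseteq(s)^\uparrow$. Put $a_i:=w_i\wedge p$, $b_i:=w_i\wedge q$, $A_i:=d(r,a_i)$, and $B_i:=d(r,b_i)$. We claim that
\begin{equation}\label{eqn:steps}
u(a_{i-1})-u(a_i)\geq\sigma_i(A_i-A_{i-1}),\qquad
u(b_i)-u(b_{i-1})\geq\sigma_i(B_i-B_{i-1}).
\end{equation}
By (M4), $l_i=d(p,w_i)-d(p,w_{i-1})=-(A_i-A_{i-1})+(B_i-B_{i-1})$.

Suppose $w_{i-1}\prec w_i$. Then $a_{i-1}\preceq a_i$ and $b_{i-1}\preceq b_i$. Moreover $l_i=d(r,w_i)-d(r,w_{i-1})=(A_i-A_{i-1})+(B_i-B_{i-1})$. Thus $a_i=a_{i-1}$ and $B_i-B_{i-1}=l_i$, and the first inequality is trivial. We have $b_i\vee w_{i-1}=w_i$ and $b_i\wedge w_{i-1}=b_{i-1}$. The submodular inequality for this pair gives $u(b_i)-u(b_{i-1})\geq u(w_i)-u(w_{i-1})=\sigma_il_i$, which is the second.

Suppose $w_{i-1}\succ w_i$. In the same way $b_i=b_{i-1}$ and $A_i-A_{i-1}=-l_i$. The pair $a_{i-1},w_i$ has join $w_{i-1}$ and meet $a_i$. So $u(a_{i-1})-u(a_i)\geq u(w_{i-1})-u(w_i)=-\sigma_il_i$. This proves (\ref{eqn:steps}).

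Let $T_i:=A_i/P+B_i/Q-1$. Then $T_0=T_m=0$, and $T_i\leq0$ by (\ref{eqn:antipodal}). Divide the inequalities in (\ref{eqn:steps}) by $P$ and $Q$, respectively, and sum over $i$. Since $a_0=p$, $b_m=q$, and $a_m=b_0=r$, we obtain
\[
\frac{u(p)-u(r)}{P}+\frac{u(q)-u(r)}{Q}\geq\sum_{i=1}^m\sigma_i(T_i-T_{i-1})=\sum_{i=1}^{m-1}(\sigma_i-\sigma_{i+1})T_i.
\]
The last sum is nonnegative by (\ref{eqn:slopes}). $\Box$

\subsubsection{Proof of Proposition~\ref{prop:algorithm}}
\begin{Lem}\label{lem:local}
Let $F:D^n\to\QQ$ be locally submodular. If $x$ minimizes $F$ over $(x)^\uparrow\cup(x)^\downarrow$, then $x$ minimizes $F$ over $D^n$.
\end{Lem}
\begin{proof}
Suppose not. As $\mGamma^n$ is connected, there is a sequence $x=x^0,\ldots,x^m$ with consecutive terms comparable and $F(x^m)<F(x)$. Choose it to minimize first $\alpha:=\max_iF(x^i)$, and then the number of indices attaining $\alpha$. Let $i$ be the last such index. Then $i<m$ and $F(x^{i+1})<\alpha$. The hypothesis on $x$ gives $i>0$.

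If $x^{i-1}$ and $x^{i+1}$ are comparable, delete $x^i$. Otherwise both lie in $(x^i)^\uparrow$ or both lie in $(x^i)^\downarrow$. Then Theorem~\ref{thm:facts}~(2) lets us replace $x^i$ by points of value less than $\alpha$. Either way the choice of the sequence is contradicted.
\end{proof}

We may assume that $d\in\mLambda$ and that all members of $\mLambda$ take values in $\{0,1,\ldots,K\}$ for a constant $K$. Let $F=\sum_{t=1}^Tc_tf_t$ be an instance, with weights scaled to be integers. We may assume that no term repeats a variable: a repetition can be replaced by a new variable, tied to the old one by $d$ with a weight exceeding $K\sum_tc_t$.

Each $F_j:=\sum_t\lfloor c_t/2^j\rfloor f_t$ is locally submodular. Given $x$, Theorem~\ref{thm:facts}~(3) minimizes $F_j$ over $(x)^\uparrow$ and over $(x)^\downarrow$ in polynomial time. This either lowers $F_j$ by at least $1$ or, by Lemma~\ref{lem:local}, shows that $x$ is optimal. The function $F_j-2F_{j+1}$ is a $0$-$1$ combination of the $f_t$. Hence a minimizer of $F_{j+1}$ is within $TK$ of the minimum of $F_j$, and $TK+1$ descent steps turn it into a minimizer of $F_j$. Start from the least $j$ for which all weights $\lfloor c_t/2^j\rfloor$ vanish, and go down to $F_0=F$. This takes polynomial time. $\Box$

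\section{Submodular function in the oracle model}\label{sec:oracle}

\subsection{Product of lattices}
Let ${\cal L}$ be a finite lattice, and let $y$ be a random element of ${\cal L}$ with a given rational distribution. For $c\preceq a$ and a function $g$ defined at least on $[{\bf 0},a]$, put
\[
\Delta_g(c,a):=\EE\,[\,g(y\wedge a)-g(y\wedge c)\,].
\]
The algorithm rests on the following result, which is proved in Section~\ref{subsec:chain_proof}. The chain in it does not depend on $g$.

\begin{Thm}\label{thm:chain}
One can compute in polynomial time a chain ${\bf 0}=c_0\prec c_1\prec\cdots\prec c_k={\bf 1}$ and rationals $1\geq\lambda_1>\cdots>\lambda_k\geq0$ such that
\[
\Delta_g(c_{j-1},c_j)\geq\lambda_j\,(g(c_j)-g(c_{j-1}))\qquad(j=1,\ldots,k)
\]
for every submodular function $g$ on ${\cal L}$.
\end{Thm}

Now let $f$ be as in Theorem~\ref{thm:lattice}. Let $\Pi\subseteq\RR^N$ be the polytope of tuples $\pi=(\pi_1,\ldots,\pi_n)$, where $\pi_i$ is a probability distribution on ${\cal L}_i$. Its vertices are the $0$-$1$ vectors $\chi_y$ of the points $y\in{\cal L}_1\times\cdots\times{\cal L}_n$.

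\begin{Prop}\label{prop:greedy}
Given a rational $\pi\in\Pi$, one can find in polynomial time, with $O(N^2)$ queries, a point $x$ and a vector $z\in\QQ^N$ such that
\[
\langle z,\chi_y\rangle\leq f(y)\ \mbox{ for all }y,\qquad \langle z,\pi\rangle\geq f(x).
\]
\end{Prop}
\begin{proof}
Apply Theorem~\ref{thm:chain} to each $({\cal L}_i,\pi_i)$. Sort the steps of all $n$ chains by nonincreasing $\lambda$; this respects the order within each chain. Performing them in this order gives a chain ${\bf 0}=x^0\prec\cdots\prec x^m={\bf 1}$ in the product, with labels $\nu_1\geq\cdots\geq\nu_m$. Put $\nu_0:=1$ and $\nu_{m+1}:=0$.

Suppose that step $l$ raises coordinate $i$ from $c$ to $a$. For $w\in{\cal L}_i$, let $x^l[w]$ be $x^l$ with coordinate $i$ replaced by $w$. The function $g_l(w):=f(x^l[w])$ is submodular on ${\cal L}_i$. For any $y$, the points $y\wedge x^l$ and $x^l[y_i\wedge c]$ have meet $y\wedge x^{l-1}$ and join $x^l[y_i\wedge a]$. Therefore
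\[
f(y\wedge x^l)-f(y\wedge x^{l-1})\geq g_l(y_i\wedge a)-g_l(y_i\wedge c)=:\zeta_l(y).
\]
Summation gives $f(y)\geq f({\bf 0})+\sum_l\zeta_l(y)$. Each $\zeta_l$ depends on a single coordinate. So the right-hand side equals $\langle z,\chi_y\rangle$ for a vector $z$ computed from the tables of the $g_l$, with the constant absorbed in the first block. By Theorem~\ref{thm:chain},
\[
\langle z,\pi\rangle\geq f(x^0)+\sum_{l=1}^m\nu_l\,(f(x^l)-f(x^{l-1}))=\sum_{l=0}^m(\nu_l-\nu_{l+1})f(x^l).
\]
This is a convex combination of the values $f(x^l)$. Let $x$ be the best of the points $x^l$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:lattice}.}
We use two standard tools.
\begin{itemize}
\item[(a)] A deterministic algorithm decides, in oracle-polynomial time in $N$, whether a possibly empty $0$-$1$ polytope in $\RR^N$ given by a separation oracle is empty \cite[Lemma 6.2.4, Theorem 6.4.1]{GLS}.
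\item[(b)] Given $z\in\QQ^N$ and a positive integer $B$, one can compute in polynomial time an integer vector $\bar z$ with $\|\bar z\|_\infty\leq2^{4N^3}B^{N(N+2)}$ such that $\langle\bar z,b\rangle$ and $\langle z,b\rangle$ have the same sign for all integer vectors $b$ with $\|b\|_1<B$ \cite{FT}.
\end{itemize}
Run the algorithm in (a), and answer each query $\pi$ as follows. If $\pi\notin\Pi$, return the normal of a constraint of $\Pi$ that $\pi$ violates. If $\pi\in\Pi$, compute $x$ and $z$ by Proposition~\ref{prop:greedy}, and record $x$. Then apply (b) with $B=qN+1$, where $q$ is the least common denominator of the entries of $\pi$. Return $\bar z$, or a unit vector if $\bar z=0$.

These answers are valid for the empty polytope. Their size is polynomial in $N$ and the size of the query, independently of $f$. Hence the algorithm reports ``empty'' after a number of steps polynomial in $N$.

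We claim that some recorded point minimizes $f$. Suppose not, and let $P^*$ be the convex hull of the vectors $\chi_y$ of the minimizers $y$. For each query $\pi\in\Pi$ and each minimizer $y$,
\[
\langle z,\pi\rangle\geq f(x)>f(y)\geq\langle z,\chi_y\rangle.
\]
Applying (b) to $b=q(\pi-\chi_y)$ gives $\langle\bar z,\pi\rangle>\langle\bar z,\chi_y\rangle$. So all answers given are also valid for $P^*$. The algorithm would then report that $P^*$ is empty, a contradiction. It remains to output the best recorded point. $\Box$

\subsection{Product of stars}\label{subsec:stars}
Let $\mGamma=K_{1,k}$ have center $0$, leaves $1,\ldots,k$, and unit lengths. Orient it so that $0$ is the lower end of every edge. A function $f$ on $\{0,1,\ldots,k\}^n$ is $k$-submodular if and only if it is submodular on $(z)^\downarrow$ for each $z\in\{1,\ldots,k\}^n$ and every section $u$ satisfies $u(i)+u(j)\geq2u(0)$ for distinct leaves $i,j$~\cite{WZ}. These conditions are equivalent to (C1) and (C2), and also to (S1) and (S2).

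\paragraph{Proof of Theorem~\ref{thm:lower}.}
Let $|x|$ be the number of nonzero coordinates of $x$. For $z\in\{1,\ldots,k\}^n$, let $a_z(x)$ be the number of coordinates in which $x$ and $z$ agree. Put $t:=\lceil n/2\rceil-1$ and
\[
f_z(x):=|x|-2\max\{0,\,a_z(x)-t\}.
\]
On each Boolean lattice $(z')^\downarrow$, both $|x|$ and $a_z(x)$ are nondecreasing modular functions. Since $-2\max\{0,a-t\}$ is concave in $a$, $f_z$ is submodular there. For a section $u$ in coordinate $e$, we have $u(i)-u(0)=1$ for each leaf $i\neq z_e$, and $u(z_e)-u(0)\geq-1$. Thus $f_z$ is $k$-submodular, and so is $x\mapsto|x|$.

We have $f_z(z)=2t-n<0$, whereas $f_z(x)=|x|\geq0$ unless $a_z(x)\geq n/2$. For fixed $x$ and uniformly random $z$, Markov's inequality gives
\[
\Pr[a_z(x)\geq n/2]\leq\frac{\EE\,(k-1)^{a_z(x)}}{(k-1)^{n/2}}\leq\rho^n,\qquad\rho:=\frac{2\sqrt{k-1}}{k}<1.
\]
Take an algorithm that makes at most $q$ queries. Fix its random bits and run it on $x\mapsto|x|$. With probability at least $1-(q+1)\rho^n$ over $z$, all its queries and its output satisfy $a_z<n/2$. In that event it runs identically on $f_z$, and its output does not minimize $f_z$. Averaging over the random bits gives $(q+1)\rho^n\geq1/2$. $\Box$

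\subsection{Proof of Theorem~\ref{thm:chain}}\label{subsec:chain_proof}
Let ${\cal S}_a$ be the polyhedral cone of submodular functions on $[{\bf 0},a]$. The quantity $\Delta_g(c,a)$ is linear in $g$, and $\Delta_g(c,a)=\Delta_g(c,b)+\Delta_g(b,a)$ for $c\preceq b\preceq a$. Submodularity for the pair $y\wedge a$, $b$ gives
\begin{equation}\label{eqn:basic}
\Delta_g(b,a)\geq\EE\,g((y\wedge a)\vee b)-g(b)\qquad(g\in{\cal S}_a,\ b\preceq a).
\end{equation}
For $c\prec a$, define
\[
s(c,a):=\inf\{\Delta_g(c,a)\mid g\in{\cal S}_a,\ g(a)-g(c)=1\}.
\]
This is a linear program of polynomial size, possibly with value $-\infty$. The function equal to $0$ on $[{\bf 0},c]$ and to $1$ elsewhere is feasible, so $s(c,a)\leq1$. If $a$ covers $c$, then $(y\wedge a)\vee c\in\{c,a\}$, and (\ref{eqn:basic}) gives $s(c,a)\geq0$. Hence
\[
\lambda(c):=\max_{a\succ c}s(c,a)\in[0,1]\qquad(c\neq{\bf 1}).
\]

\begin{Lem}\label{lem:all}
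If $s(c,a)$ is finite, then $\Delta_g(c,a)\geq s(c,a)(g(a)-g(c))$ for all $g\in{\cal S}_a$.
\end{Lem}
\begin{proof}
When $g(a)>g(c)$, this is the definition. In general, let $g^*$ be an optimal solution of the linear program. The inequality holds for $g+tg^*$ when $t$ is large, and it holds with equality for $tg^*$. Subtract.
\end{proof}

\begin{Lem}\label{lem:down}
Let $c\neq{\bf 1}$, $c\preceq b$, and $g\in{\cal S}_b$. If $b$ minimizes $g$ over $[c,b]$, then $\Delta_g(c,b)\geq\lambda(c)(g(b)-g(c))$.
\end{Lem}
\begin{proof}
We use induction on the size of $[c,b]$. The case $b=c$ is trivial. Let $b\succ c$. Since $s(c,b)\leq\lambda(c)$, there is $g^*\in{\cal S}_b$ with $g^*(b)-g^*(c)=1$ and $\Delta_{g^*}(c,b)\leq\lambda(c)$. Let $t\geq0$ be the largest number for which $b$ minimizes $g':=g+tg^*$ over $[c,b]$. It exists because $g^*(b)>g^*(c)$. By the maximality of $t$, some $b'\in[c,b]\setminus\{b\}$ also minimizes $g'$ over $[c,b]$.

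By (\ref{eqn:basic}), $\Delta_{g'}(b',b)\geq0$. The induction hypothesis for $b'$ and $g'$ then gives
\[
\Delta_{g'}(c,b)\geq\Delta_{g'}(c,b')\geq\lambda(c)(g'(b')-g'(c))=\lambda(c)(g(b)-g(c)+t).
\]
On the other hand $\Delta_{g'}(c,b)\leq\Delta_g(c,b)+t\lambda(c)$. The lemma follows.
\end{proof}

\begin{Lem}\label{lem:decrease}
Let $c'$ be a maximal element among those $a\succ c$ with $s(c,a)=\lambda(c)$. If $c'\neq{\bf 1}$, then $\lambda(c')<\lambda(c)$.
\end{Lem}
\begin{proof}
Write $\lambda:=\lambda(c)$, and suppose that $s(c',a)\geq\lambda$ for some $a\succ c'$. Adding the inequalities of Lemma~\ref{lem:all} for $(c,c')$ and $(c',a)$, we get
\begin{equation}\label{eqn:monotone}
\Delta_h(c,a)\geq\lambda(h(a)-h(c))\quad\mbox{for every nondecreasing $h\in{\cal S}_a$.}
\end{equation}
Take any $g\in{\cal S}_a$, and let $b$ minimize $g$ over $[c,a]$. Define
\[
h(x):=\min\{g(w)\mid x\vee b\preceq w\preceq a\}\qquad(x\preceq a).
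\]
This function is nondecreasing. It is submodular: if $w,w'$ attain the minima for $x,x'$, then $w\wedge w'$ is feasible for $x\wedge x'$, and $w\vee w'$ is feasible for $x\vee x'$. Moreover $h(x)\leq g(x\vee b)$, $h(a)=g(a)$, and $h$ equals $g(b)$ on $[{\bf 0},b]$. By (\ref{eqn:basic}) and (\ref{eqn:monotone}),
\[
\Delta_g(b,a)\geq\EE\,h(y\wedge a)-g(b)=\Delta_h(c,a)\geq\lambda(g(a)-g(b)).
\]
Lemma~\ref{lem:down} gives $\Delta_g(c,b)\geq\lambda(g(b)-g(c))$. Thus $\Delta_g(c,a)\geq\lambda(g(a)-g(c))$ for all $g\in{\cal S}_a$. So $s(c,a)\geq\lambda$, contrary to the maximality of $c'$.
\end{proof}

Start with $c_0:={\bf 0}$. While $c_{j-1}\neq{\bf 1}$, put $\lambda_j:=\lambda(c_{j-1})$ and let $c_j$ be a maximal element with $s(c_{j-1},c_j)=\lambda_j$. This requires at most $|{\cal L}|^2$ linear programs. The $\lambda_j$ decrease by Lemma~\ref{lem:decrease}, and Lemma~\ref{lem:all} gives the required inequalities. $\Box$

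\section{Minimum 0-extension problems}\label{sec:ext}

\subsection{Potential of a directed metric}
The asymmetry of a modular directed metric can be moved into unary terms.

\begin{Lem}\label{lem:potential}
Let $\mu$ be modular.
\begin{itemize}
\item[{\rm (1)}] There is $\varphi:D\to\QQ$ with $\mu(x,y)=d(x,y)+\varphi(y)-\varphi(x)$ for all $x,y$.
\item[{\rm (2)}] Let $o$ be admissible. Both $\varphi$ and $-\varphi$ are $o$-convex if and only if $\mu$ is orbit-invariant and every biased pair is comparable.
\item[{\rm (3)}] If $\omega$ improves $\mu$, then it improves $d$, $\varphi$, and $-\varphi$.
\end{itemize}
\end{Lem}
\begin{proof}
(1). The function $\alpha:=\mu-d$ is antisymmetric. Let $m\in I(x,y)$. The triangle inequalities of $\mu$ for $(x,m,y)$ and $(y,m,x)$ add up to an equality, so both are tight. Hence $\alpha(x,y)=\alpha(x,m)+\alpha(m,y)$. Choosing $m\in I(s,x)\cap I(x,y)\cap I(y,s)$ gives $\alpha(s,x)+\alpha(x,y)+\alpha(y,s)=0$. Fix $s$ and put $\varphi:=\alpha(s,\cdot)$.

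(2). For a 4-cycle $(x,y,y',x')$ we have $d(x,y)=d(x',y')$ by (M1). So orbit-invariance says that $\varphi(x)+\varphi(y')=\varphi(y)+\varphi(x')$ on every 4-cycle. This is (C1) for both $\varphi$ and $-\varphi$. For $z\in I(x,y)$, part (1) turns (\ref{eqn:biased}) into
\[
2\bigl(d(x,y)\varphi(z)-d(z,y)\varphi(x)-d(x,z)\varphi(y)\bigr).
\]
Thus a pair is biased exactly when it is concave for $\varphi$ or for $-\varphi$.

(3). The distribution $\omega$ also improves $(x,y)\mapsto\mu(y,x)$, and hence $d$. So (\ref{eqn:midpoint}) holds. For the sections of $\mu$ we have $\EE\,\mu(x,\vartheta(x,y))\leq\mu(x,y)/2$ and $\EE\,\mu(\vartheta(x,y),x)\leq\mu(y,x)/2$. Substituting (1) and (\ref{eqn:midpoint}) gives (\ref{eqn:improve}) for $\varphi$ and for $-\varphi$, respectively.
\end{proof}

\subsection{Proof of the main theorem (Theorem~\ref{thm:main})}
Suppose that the condition holds. By Lemma~\ref{lem:potential}~(2) and Theorem~\ref{thm:sufficient}, all members of
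\[
\mLambda:=\{d,\varphi,-\varphi\}\cup\{d(s,\cdot)\mid s\in D\}\cup\Phi
\]
are locally submodular for $o$. By Lemma~\ref{lem:potential}~(1), every instance of {\bf 0-Ext}$[\mu;\Phi]$ is, up to a constant, an instance of {\bf VCSP}$[\mLambda]$. Proposition~\ref{prop:algorithm} solves it in polynomial time.

Suppose that the condition fails. If $\mu$ is not modular, then the subproblem {\bf 0-Ext}$[d]$ is NP-hard by Theorem~\ref{thm:H}. Let $\mu$ be modular, and assume that some $\omega$ improves all members of $\mLambda_\mu\cup\Phi$. By Lemma~\ref{lem:potential}~(3) and Theorem~\ref{thm:necessary}, there is an admissible $o$ for which $\varphi$, $-\varphi$, and all $f\in\Phi$ are $o$-convex. By Lemma~\ref{lem:potential}~(2) the condition then holds, a contradiction. Hence no such $\omega$ exists, and the problem is NP-hard by Theorem~\ref{thm:TZ}.

Finally we describe the test. Modularity, orbit-invariance, biased pairs, and concave pairs are read off from the tables. Give each edge of $\mGamma$ a variable in ${\rm GF}(2)$ recording its direction. Admissibility is a system of linear equations in these variables. Call a path {\em monotone} if it is ascending or descending. For a path of length two in $\mGamma^k$, this is one linear equation. Condition (C1) says that $(p,r,q)$ is monotone for every 4-cycle $(p,r,q,t)$ with $f(p)+f(q)<f(r)+f(t)$. By (M2), a pair is comparable exactly when one fixed shortest path joining it is monotone. So the required orientations are the solutions of a linear system of polynomial size over ${\rm GF}(2)$. $\Box$

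\subsection{Examples and further consequences}\label{subsec:examples}

\paragraph{A new tractable family.}
Take a modular lattice with an orbit-invariant directed metric, and a modular semilattice with a symmetric orbit-invariant metric, each supported on the covering graph. Glue the top of the first to the bottom of the second, take the path metric, and orient as in the Hasse diagram. An incomparable pair $x,y$ lies in one of the two parts. In the lattice part, the values of (\ref{eqn:biased}) at $x\wedge y$ and $x\vee y$ sum to zero, since $\varphi$ is a modular function there. In the other part, (\ref{eqn:biased}) vanishes at $x\wedge y$. So all biased pairs are comparable, and the problem is polynomially solvable. In general the graph is neither a star nor the covering graph of a lattice.

\paragraph{A new hard metric.}
Let $\mGamma$ be the median graph formed by five squares $(r,e_i,t_i,e_{i+1})$, with indices modulo $5$. Let $d$ be its path metric, let $\varphi:=d(r,\cdot)/2$, and put $\mu(x,y):=d(x,y)+\varphi(y)-\varphi(x)$. This directed metric is modular and orbit-invariant, and orienting away from $r$ is admissible. The biased pairs are the edges and the pairs $\{e_i,e_{i+2}\}$, $\{t_i,t_{i+1}\}$, and $\{e_i,t_{i+2}\}$. Up to symmetry, the pairwise biased triples are $(e_0,r,e_2)$, $(e_0,e_2,t_2)$, and $(t_0,e_1,t_1)$, and all are collinear. Thus no hardness condition of Theorem~\ref{thm:HM} applies.

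However, $e_i$ and $e_{i+2}$ are comparable only if $r$ is the lower end of exactly one of $re_i$ and $re_{i+2}$. This cannot hold for all five $i$. So {\bf 0-Ext}$[\mu]$ is NP-hard.

\begin{Rem}
Theorem~\ref{thm:main} also classifies costs $f:D^k\to\QQ\cup\{\infty\}$, such as lists of permitted locations. Let $X\neq\emptyset$ be the set where $f$ is finite. Put
\[
\delta(x):=\min_{y\in X}\sum_id(x_i,y_i),\qquad f^\circ(x):=\min_{y\in X}\Bigl(f(y)+M\sum_id(x_i,y_i)\Bigr),
\]
where the constant $M$ is so large that $f^\circ=f$ on $X$. A term $cf$ can be replaced by $cf^\circ+W\delta$ with $W$ large. Conversely, using new variables $y$, the function $f^\circ$ is expressed by $f$ and $d$, and $\delta(x)$ equals $\min_y(\epsilon f(y)+\sum_id(x_i,y_i))$ up to $O(\epsilon)$. Polynomially many bits suffice for $W$ and $\epsilon$. So $f$ may be replaced in $\Phi$ by the finite-valued functions $f^\circ$ and $\delta$.
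\end{Rem}

\begin{Cor}
Consider {\bf 0-Ext}$[\mu]$ with one additional $o$-convex term $g(x_1,\ldots,x_n)$ given by an evaluation oracle. If $(\mGamma,o)$ is the Hasse diagram of a modular lattice and $\mu$ is modular and orbit-invariant, the problem is solvable in polynomial time. If $(\mGamma,o)$ is the star of Section~\ref{subsec:stars} with $k\geq3$, exponentially many queries are needed.
\end{Cor}
\begin{proof}
In the first case $d$, $\pm\varphi$, and $g$ satisfy (S1). The objective is therefore submodular on the lattice $D^n$, and Theorem~\ref{thm:lattice} applies. The second case is Theorem~\ref{thm:lower}, with all other weights zero.
\end{proof}

\section{Concluding remark}
For costs given by tables, Theorem~\ref{thm:main} settles every finite extension of the minimum $0$-extension problem. In the oracle model our results are not a full classification. All lattices are tractable and stars with at least three leaves are not, but we have not determined the boundary among modular semilattices. Our algorithms also rely on linear programming, and we do not know a combinatorial algorithm for Theorem~\ref{thm:main} or Theorem~\ref{thm:lattice}.

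\end{document}
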